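# Radiative Transfer and Diffusion of Bloch Waves for Maxwell's Equations with Dilute Defects

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Maxwell's equations in a periodic medium with random defects of density $h^2$ and arbitrary strength. Up to times $h^{-2-\gamma}$, the energy of a quasi-monochromatic wave obeys a polarized radiative transfer equation on the Fermi surface, with probability tending to one. The cross section is the exact one of a single defect. The coherent part of a Bloch wave packet follows a damped Schrödinger equation. If the scattering is mixing, the energy diffuses after the kinetic time. The coefficients are merely measurable and bands may cross. For finitely many kinds of defects, the results hold at almost every frequency of any interval in which the Fermi surfaces contain no piece of a plane. For homogeneous particles in vacuum they hold at every frequency.

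## 1. Introduction.

Our subject is the long time behaviour of light in a photonic crystal with randomly placed defects. The period is the unit of length, and the wavelength and the defects are of comparable size. The defects have density $h^2\ll1$, but they are not weak. A missing inclusion is a typical example.

Allaire, Palombaro and Rauch [1] follow a Bloch wave packet of width $1/h$ for times of order $h^{-2}$ (in their units the period is $h$ and the time is $1/h$). For a smooth modulation of size $h^2$ they show that the packet stays coherent, with an envelope governed by a Schrödinger equation. Defects of density $h^2$ act on the same time scale, but they scatter into all Bloch waves of the same frequency. The expected description is radiative transfer, followed by diffusion. We prove both.

Radiative transfer was derived formally for weakly random media in [16], and for periodic backgrounds in [2], [15]. Mishchenko [14] obtains it for electromagnetic waves among sparse particles by discarding classes of diagrams. Rigorous weak coupling limits are known for the Schrödinger equation [17], [11], for lattice waves [13] and for the scalar wave equation [5]. Diffusion for the weakly random Schrödinger equation is proved in [10], [3]. The closest result to ours is that of Eng and Erdős [9]. It gives the low density limit of the Schrödinger equation in free space, in expectation and on the kinetic scale, for a smooth and small single site potential. We know of no published proof of the low density limit for Maxwell's equations, even in vacuum, or for Bloch waves.

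There are three difficulties. A strong defect has no convergent Born series, and neighbouring defects may resonate. The perturbation multiplies the time derivative, and the resolvent is not locally compact. Finally, scattered light visits the whole Fermi surface, so band crossings cannot be avoided by a choice of data.

From Black, Drogin and Hernández [3] we take the idea of replacing diagrams by an $\ell^4$ bound on the full resolvent. Their bound rests on weak coupling. Ours comes from solving small clusters exactly and estimating the interaction between clusters by the random paving argument of [4], [18]. The covariance identity for Poisson processes then closes the energy balance in one step. A sign in that balance keeps the energy away from the crossings.

Maxwell's equations are $\partial_t(\epsilon\mathbf E)=\operatorname{curl}\mathbf H$, $\partial_t(\mu\mathbf H)=-\operatorname{curl}\mathbf E$. Write $A=\operatorname{diag}(\epsilon,\mu)$. All such matrices are measurable, real symmetric, and bounded above and below by fixed positive constants.

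**Hypothesis 1.1 (Dilute defects).** The crystal $A_0$ is $\mathbb Z^3$-periodic. The defects $A_\alpha$ are indexed by a compact metric space $\mathfrak D$ with a probability measure $d\alpha$. They satisfy $A_\alpha=A_0$ for $|x|\ge r-2$, and $\alpha\mapsto A_\alpha-A_0$ is continuous in $L^1$. Let $\xi$ be a Poisson process of points $p=(n,\alpha)\in\mathbb Z^3\times\mathfrak D$ with intensity $h^2dp$, where $dp$ is counting measure times $d\alpha$. Distances between points are those between their sites $n$. To prevent overlaps, a point is *retained* only if no other point lies within distance $2r$. The medium is $A_0$ plus the sum of $(A_\alpha-A_0)(\cdot-n)$ over the retained points.

Put $V_p=A_0^{-1/2}(A_\alpha-A_0)(\cdot-n)A_0^{-1/2}$, and let $V$ be the sum of the retained $V_p$. Then $u=A_0^{1/2}(\mathbf E,\mathbf H)$ solves
$$
i(1+V)\partial_tu=H_0u,\qquad H_0=iA_0^{-1/2}\begin{pmatrix}0&\operatorname{curl}\\-\operatorname{curl}&0\end{pmatrix}A_0^{-1/2}. \tag{1.1}
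$$

**Notation.** Scalar products are antilinear on the left, and $\|\cdot\|_{\mathbb P}=(\mathbb E\|\cdot\|^2)^{1/2}$. The indicator of the cell $n+[0,1)^3$ is $\chi_n$. We identify $L^2(\mathbb R^3;\mathbb C^6)$ with $\ell^2(\mathbb Z^3;\mathfrak h)$, where $\mathfrak h=L^2([0,1)^3;\mathbb C^6)$, and write $B_{mn}$ for the blocks of an operator. The Bloch transform is $\hat u(\theta)=\sum_ne^{-i\theta\cdot n}u(\cdot+n)$, for $\theta\in\mathbb T^3=\mathbb R^3/2\pi\mathbb Z^3$. A periodic operator $B$ is identified with its symbol $B(\theta)$, an operator on $\mathfrak h$.

**Definition 1.2.** For $\lambda>0$ the **Fermi surface** $S_\lambda$ is the set of $\theta$ for which $\lambda$ is an eigenvalue of $H_0(\theta)$. A point of $S_\lambda$ is **regular** if the eigenvalue continues with constant multiplicity to an analytic band $\omega(\theta)$ with group velocity $v=\nabla\omega\neq0$. At a regular point:

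- $\Pi$ is the orthogonal projection on the eigenspace $\mathbb K(\theta)$;
- $d$ is the minimum of $|v|$, $\lambda/2$, and the distance from $\lambda$ to the rest of the spectrum of $H_0(\theta)$;
- $\kappa$ is the norm of the second fundamental form of $S_\lambda$.

The measure $\nu_\lambda$ is $(2\pi)^{-3}|v|^{-1}$ times area on the regular part.

Fix a frequency $\underline\omega>0$. Let $S$ be the regular part of $S_{\underline\omega}$, and $\nu=\nu_{\underline\omega}$.

**Hypothesis 1.3 (Dispersion).** There are $C,\sigma>0$ such that, for $\lambda$ near $\underline\omega$, the set $S_\lambda$ contains no open piece of a plane and
$$
\nu_\lambda\{\min(d,\kappa)\le\delta\}\le C\delta^\sigma\qquad\text{for all }\delta>0. \tag{1.2}
$$

Under this hypothesis the blocks of the outgoing resolvent $R=(H_0-\underline\omega-i0)^{-1}$ exist (Lemma 3.2).

**Hypothesis 1.4 (No trapping).** If $V$ is a finite sum of $V_p$ with mutual distances greater than $2r$, then $j=\underline\omega VRj$ has no nonzero compactly supported solution in $L^2$.

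**Proposition 1.5.**

**i.** *Let $J\subset(0,\infty)$ be an open interval in which no $S_\lambda$ contains an open piece of a plane. Then Hypothesis 1.3 holds outside a discrete subset of $J$. If $\mathfrak D$ is finite, both hypotheses hold for almost every $\underline\omega\in J$.*

**ii.** *Let $A_0=I$ and $\underline\omega<\pi$. Suppose each $A_\alpha$ is constant on a compact set with connected complement and equals $I$ elsewhere. Then both hypotheses hold.*

Part ii covers a Poisson cloud of particles in $\mathbb R^3$ at any frequency. Choose the unit of length so that $\underline\omega<\pi$, and let $\alpha$ record the position in the cell, the orientation and the size.

**Definition 1.6.** The **transition operator** of a defect is $\mathsf T_p=(1-\underline\omega V_pR)^{-1}\underline\omega V_p$. For $\theta,\theta'\in S$ the scattering amplitude $\mathsf T_\alpha(\theta,\theta'):\mathbb K(\theta')\to\mathbb K(\theta)$ and its forward average are
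$$
\mathsf T_\alpha(\theta,\theta')=\sum_{m,n}e^{-i\theta\cdot m+i\theta'\cdot n}\,\Pi(\theta)(\mathsf T_{(0,\alpha)})_{mn}\Pi(\theta'),\qquad \Sigma(\theta)=\int\mathsf T_\alpha(\theta,\theta)\,d\alpha .
$$

In the variables $(T,X)=(h^2t,h^2x)$, the radiative transfer equation for the coherence matrix $\mathcal W(T,X,\theta)\in\operatorname{Hom}\mathbb K(\theta)$ is
$$
(\partial_T+v\cdot\partial_X)\mathcal W=i(\Sigma \mathcal W-\mathcal W\Sigma^*)+2\pi\iint\mathsf T_\alpha(\theta,\theta')\mathcal W(\theta')\mathsf T_\alpha(\theta,\theta')^*\,d\nu(\theta')\,d\alpha. \tag{1.3}
$$
We use its dual form. A test function $e^{ik\cdot X}b(\theta)$, with $b=\Pi b\Pi$ bounded on $S$, evolves by
$$
\partial_Tb=(ik\cdot v+\mathcal L)b,\qquad \mathcal Lb=i(b\Sigma-\Sigma^*b)+\mathcal L_+b, \tag{1.4}
$$
$$
\mathcal L_+b(\theta)=2\pi\iint\mathsf T_\alpha(\theta',\theta)^*\,b(\theta')\,\mathsf T_\alpha(\theta',\theta)\,d\nu(\theta')\,d\alpha .
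$$
Put $e_k=e^{ih^2k\cdot x}$. The number $\langle u,e_kau\rangle$ is the Bloch–Wigner transform of $u$ tested on $e^{ik\cdot X}a(\theta)$.

**Definition 1.7.** Fix a compact $S_0\subset S$. Deterministic data $f=f^h$ are **quasi-monochromatic** if
$$
\|f\|=1,\qquad \|\,|x|f\|\le h^{-3},\qquad \|(H_0-\underline\omega)f\|+\|\operatorname{dist}(\theta,S_0)\hat f\|\le Ch .
$$
To apply a function $b$ on $S$ to $f$, compose $b$ with the nearest point projection in a small fixed neighbourhood of $S_0$, and set it equal to zero elsewhere.

In the three theorems, Hypotheses 1.1, 1.3 and 1.4 hold, and $u$ solves (1.1) with quasi-monochromatic initial value $f$.

**Theorem 1.8 (Radiative transfer).** *There is $\gamma>0$ with the following property. Let $a$ be a smooth map from $\mathbb T^3$ to the bounded operators on $\mathfrak h$, and let $b_T$ solve (1.4) with $b_0=\Pi a\Pi$. Then, uniformly for $k$ in bounded sets and $0\le T\le h^{-\gamma}$,*
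$$
\big\|\langle u(T/h^2),e_ka\,u(T/h^2)\rangle-\langle f,e_kb_Tf\rangle\big\|_{\mathbb P}\le Ch^\gamma .
$$

Next take $\underline\theta\in S$ and an orthonormal basis $\varphi_l$ of $\mathbb K(\underline\theta)$, extended $\underline\theta$-periodically to $\mathbb R^3$. For a normalized Schwartz profile $w(0)=(w_l(0))$, the packet $f=h^{3/2}\sum_lw_l(0,hx)\varphi_l(x)$ is quasi-monochromatic. These are the data of [1].

**Theorem 1.9 (The coherent wave).** *Let $\partial_Tw=\frac i2\partial_\theta^2\omega(\underline\theta)(\partial,\partial)w+i\Sigma(\underline\theta)w$, and put*
$$
u_{\rm coh}=h^{3/2}e^{-i\underline\omega t}\sum_lw_l\big(h^2t,h(x-v(\underline\theta)t)\big)\varphi_l(x).
$$
*For deterministic $y\in L^2$ and $0\le t\le h^{-2-\gamma}$, one has $\|\langle y,u(t)-u_{\rm coh}(t)\rangle\|_{\mathbb P}\le Ch^\gamma\|y\|$.*

**Theorem 1.10 (Diffusion).** *Suppose that $\operatorname{Im}\Sigma\ge c\Pi$ on $S$ with $c>0$, and that $\ker\mathcal L=\mathbb C\Pi$. Define*
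$$
D(k)=\frac{\int (k\cdot v)\operatorname{tr}c_k\,d\nu}{\int\operatorname{tr}\Pi\,d\nu},\qquad \mathcal Lc_k=-(k\cdot v)\Pi .
$$
*Then $D(k)>0$ unless $k\cdot v$ vanishes on $S$. Suppose also that $\|\,|x|f\|=O(h^{-2})$, and let $T\to\infty$ with $T\le h^{-\gamma}$. In the variable $h^2x/\sqrt T$, the energy density at time $T/h^2$ converges weakly, in probability, to the Gaussian measure with Fourier transform $e^{-D(k)}$.*

**Remark 1.11.** **i.** The matrix $-i\Sigma$ takes the place of the ray average in [1]. Its dissipative part is the total scattering rate, and (1.3) accounts for the energy that the packet loses. **ii.** A piece of a plane in $S_\lambda$ extends by analyticity to the whole plane. So there is none if the lift of $S_\lambda$ to $\mathbb R^3$ has bounded components. **iii.** The exponent $\gamma$ is small and is not computed. Nothing is claimed for later times.

## 2. $L^2(\mathbb R^3)$ estimates

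Let $P=1+V$. The operator $H=P^{-1}H_0$ is selfadjoint for the energy $\langle u,Pu\rangle$. For $z=\lambda+i\eta$ with $0<\eta\le1$ put
$$
G(z)=(H_0-zP)^{-1}=i\int_0^\infty e^{izt}e^{-itH}P^{-1}dt,\qquad G_0(z)=(H_0-z)^{-1}.
$$
For every configuration of defects,
$$
\|G\|\le C/\eta,\qquad \operatorname{Im}G=\eta G^*PG=\eta GPG^*,\qquad\int_{\mathbb R}\|G(z)y\|^2d\lambda\le C\|y\|^2/\eta. \tag{2.1}
$$
The local energy inequality gives a finite speed of propagation that depends only on the bounds for $A$. Hence
$$
\|G_{mn}\|\le C\eta^{-1}e^{-c\eta|m-n|}. \tag{2.2}
$$
For the same reason, if $g$ ranges over a bounded subset of $\bigcap_sH^s(\mathbb R)$, the blocks of $g(H_0)$ decay uniformly faster than any power of $|m-n|$.

**Conventions.** A small $\beta\in(0,1/10]$ is chosen at the end. From now on
$$
\eta=h^{2+\beta},\qquad I=[\underline\omega-h^{1/2},\underline\omega+h^{1/2}],\qquad z=\lambda+i\eta\ \text{ with }\lambda\in I,
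$$
unless stated otherwise. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le Ch^{-C'\beta}Y$ for small $h$, with $C'$ independent of $\beta$. The exponent $\sigma>0$ is independent of $\beta$ and is decreased finitely many times.

## 3. The purely periodic case

### 3.1. Fermi surfaces

One has $e^{-ik\cdot x}H_0e^{ik\cdot x}=H_0+k\cdot\Lambda$, with bounded periodic matrices $\Lambda=(\Lambda_1,\Lambda_2,\Lambda_3)$. Thus $H_0(\theta)$ is unitarily equivalent to the analytic family $H_0(0)+\theta\cdot\Lambda$.

Its nonzero spectrum is discrete. Indeed, let $\mathcal C=A_0^{1/2}H_0(\theta)A_0^{1/2}$, which has constant coefficients. The compression of $A_0$ to $\ker\mathcal C$ is invertible, and $\mathcal C$ has compact inverse on the orthogonal complement. So $\mathcal C-\lambda A_0$ is Fredholm for $\lambda\ne0$. Locally, the eigenvalues near any $\lambda>0$ are therefore those of an analytic Hermitian matrix.

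Around a regular point with $d\ge\delta$, the band is isolated on a complex ball of radius $c\delta$. It keeps its multiplicity there by analytic continuation. Perturbation theory and Cauchy's inequalities give
$$
\Pi\Lambda\Pi=v\Pi,\qquad\|\partial_\theta^l\Pi\|+|\partial_\theta^lv|\le C_l\delta^{-|l|}. \tag{3.1}
$$
The flow of $v/|v|^2$ for time $s$ carries $S_\lambda$ to $S_{\lambda+s}$. If it starts from $d\ge\delta$ and $|s|\le c\delta^3$, then by (3.1)
$$
\text{it stays in } d\ge\delta/2,\ \text{ moves }\theta\text{ by at most }2|s|/\delta,\ \text{ and has Jacobian }1+O(|s|\delta^{-3}). \tag{3.2}
$$
The Jacobian refers to the measures $\nu_\lambda$ and $\nu_{\lambda+s}$.

**Lemma 3.1.** *For $J$ as in Proposition 1.5, estimate (1.2) holds locally uniformly outside a discrete subset of $J$.*

*Proof.* Work over a compact subinterval. The set $\{(\theta,\lambda):\theta\in S_\lambda\}$ is compact and semianalytic. Its regular part and the functions $v$ and $d_1=\min(d,\kappa)$ are given by first order formulas, so they are globally subanalytic [8]. In particular the regular parts of the $S_\lambda$ have bounded area. Since they are analytic and nowhere planar, $\nu_\lambda\{d_1=0\}=0$.

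By [7], the volume of the members of a globally subanalytic family, where finite, is a polynomial in globally subanalytic functions of the parameters and in their logarithms. So
$$
m(\lambda,\delta)=\nu_\lambda\{\delta<d_1\le2\delta\}
$$
is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. By the coarea formula, $\int m\,d\lambda$ is at most a constant times the volume of the projection of $\{0<d_1\le2\delta\}$ to $\mathbb T^3$. This volume tends to zero, and for small $\delta$ it is a polynomial in $\log\delta$ with Puiseux coefficients. Hence it is $O(\delta^{2\sigma})$ for some $\sigma>0$.

The definable set $\{m>\delta^\sigma\}$ thus has slices in $\lambda$ of measure $O(\delta^\sigma)$. For small $\delta$ they consist of a fixed number of points and intervals, whose ends converge as $\delta\to0$. Away from the finitely many limits, $m\le\delta^\sigma$ for small $\delta$. Sum over dyadic $\delta$. For larger $\delta$ use the area bound. ∎

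### 3.2. The resolvent

Assume Hypothesis 1.3. No band near $\underline\omega$ is constant, so for almost every $\theta$ all eigenvalues near $\underline\omega$ are regular. For $g$ supported near $\underline\omega$, the coarea formula gives $g(H_0)=\int g(\lambda)\rho(\lambda)\,d\lambda$ blockwise, where
$$
\rho(\lambda)_{mn}=\int e^{i\theta\cdot(m-n)}\Pi(\theta)\,d\nu_\lambda,\qquad \operatorname{tr}\rho(\lambda)_{nn}\le C .
$$
Fix a smooth cutoff $0\le\phi_1\le1$ that equals one near $\underline\omega$ and has small support. Put $W(z)=\phi_1(H_0)^2G_0(z)$. By §2, the blocks of $G_0-W$ decay rapidly.

**Lemma 3.2.** *The functions $\rho(\lambda)_{mn}$ on $\operatorname{supp}\phi_1$, and $W(z)_{mn}$ and $G_0(z)_{mn}$ near $\underline\omega$ in the closed upper half plane, have $C^\sigma$ norms at most $C\langle m-n\rangle^{-\sigma}$.*

*Proof.* Use (3.2) with $\delta=|s|^{1/6}$, and (1.2) for the remaining points. This gives
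$$
\|\rho(\lambda+s)_{mn}-\rho(\lambda)_{mn}\|\le C\langle m-n\rangle|s|^\sigma .
$$
For the decay, cover $\{d_1\ge\delta\}\subset S_\lambda$ by patches of diameter $\delta^C$, each a graph over a tangent plane. Let $e=(m-n)/|m-n|$. On each patch, either a first derivative of $e\cdot\theta$ has modulus at least $1/4$, or a second directional derivative has modulus at least $c\delta$. A partition of unity, integration by parts and van der Corput's lemma give
$$
\|\rho(\lambda)_{mn}\|\le C\delta^{-C}\langle m-n\rangle^{-1/2}+C\delta^\sigma .
$$
Optimize in $\delta$, interpolate the two estimates, and decrease $\sigma$. The statements for $W$ and $G_0$ follow because the Cauchy integral is bounded on Hölder spaces. ∎

For a vector or a Hilbert–Schmidt operator $y$, let $\|y\|_q$ be the $\ell^q$ norm of the sequence $\|\chi_my\|$, using Hilbert–Schmidt norms in the second case. Write
$$
W=\mathsf wU\mathsf w,\qquad \mathsf w=\phi_1(H_0)|H_0-z|^{-1/2},\qquad U\text{ unitary}.
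$$

**Lemma 3.3.** *Put $N_2=h^{-1}$, $N_4=h^{-1/2+\sigma}$, $N_\infty=1$. After decreasing $\sigma$,*
$$
\|\mathsf w\chi_n\|_2\prec1,\qquad\|\mathsf wy\|_q\prec N_q\|y\|_2\quad(q=2,4,\infty),\qquad\int_I\|\mathsf wy\|_2^2\,d\lambda\prec\|y\|_2^2 .
$$

*Proof.* All the claims except $q=4$ follow from the spectral theorem and the bound on $\operatorname{tr}\rho_{nn}$. Lemma 3.2 also gives $\|(\mathsf w^2)_{mn}\|\prec\langle m-n\rangle^{-\sigma}$.

For $q=4$, by duality it suffices to bound $\|\mathsf w\varpi\mathsf w\|$ for $\varpi=\sum\varpi_n\chi_n\ge0$ with $\sum\varpi_n^2\le1$. Let $\vartheta=h^{1+\sigma/6}$. The terms with $\varpi_n\le\vartheta$ contribute $O_\prec(\vartheta h^{-2})$. The other terms, denoted $\varpi'$, satisfy $\sum\varpi'_n\le1/\vartheta$. Splitting at $|m-n|=h^{-1/3}$ gives
$$
\|\mathsf w\varpi'\mathsf w\|^2\le\sum_{m,n}\varpi'_m\varpi'_n\|(\mathsf w^2)_{mn}\|^2\prec h^{-1}+h^{2\sigma/3}\vartheta^{-2}.
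$$
So $\|\mathsf w\varpi\mathsf w\|\prec h^{-1+\sigma/6}$. ∎

### 3.3. Absorbing periodic perturbations

**Lemma 3.4.** *Let $\Xi$ be periodic, with $\Xi_{mn}=0$ for $|m-n|>2r$, $\|\Xi\|\prec h^2$ and $\operatorname{Im}\Xi\ge-\eta/2$. Then $M=(H_0-z-\Xi)^{-1}$ satisfies*
$$
\|\chi_mM\|\prec h^{-1},\qquad\|M_{mn}-R_{mn}\|\prec h^\sigma\langle m-n\rangle .
$$

*Proof.* Let $\lambda+s$ be the point of the spectrum of $H_0(\theta)$ nearest to $\lambda$. Then $\|M(\theta)\|\le2/\eta$, and $\|M(\theta)\|\le2/|s|$ when $|s|\ge2\|\Xi\|$. Thus
$$
\|M(\theta)\|\prec(|s|+h^2)^{-1}.
$$
The variable $s$ has bounded density near zero, which proves the first claim.

By Lemma 3.2 it remains to estimate $\int e^{i\theta\cdot(m-n)}(M-G_0)(\theta)\,d\theta$. Since $M-G_0=M\Xi G_0$, the region $|s|>h$ contributes $O_\prec(h)$. Put $\delta=h^{1/6}$, and consider the tube swept out by $\{d\ge\delta\}\subset S_\lambda$ under the flow (3.2) for $|s|\le h$. On the rest of $\{|s|\le h\}$ one has $d\le2\delta$. By (1.2), that part contributes $O_\prec(\delta^\sigma)$.

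In the tube, the Schur complement formula gives
$$
M=\Pi\,(s-i\eta-\Pi\Xi\Pi)^{-1}\Pi+O_\prec(\delta^{-1}).
$$
Freeze $\Pi$, $\Xi$, the exponential and the Jacobian at $s=0$. This changes the integrand by $O_\prec(\delta^{-3}\langle m-n\rangle)$ and the integral by $O_\prec(h^{1/2}\langle m-n\rangle)$. The same applies to $G_0$, with $\Xi=0$. What remains on each flow line is
$$
\int_{-h}^h\big[(s-i\eta-\Pi\Xi\Pi)^{-1}-(s-i\eta)^{-1}\big]ds .
$$
The integrand is holomorphic for $\operatorname{Im}s\le0$. Moving the contour to the lower semicircle shows that the integral is $O_\prec(h)$. ∎

## 4. Finitely many defects

For a set $\mathcal A$ of sites or points, let $1_{\mathcal A}$ be the sum of the $\chi_m$ with $\operatorname{dist}(m,\mathcal A)\le r$.

**Lemma 4.1.** *Assume Hypotheses 1.3 and 1.4. Let $\mathcal A$ consist of at most $n_0$ points with mutual distances greater than $2r$, and let $V=\sum_{\mathcal A}V_p$. Then $1-\underline\omega VR$ is invertible on $\operatorname{Ran}1_{\mathcal A}$, with a bound that is uniform over such $\mathcal A$.*

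*Proof.* For $\operatorname{Im}z>0$ the inverse of $1-zVG_0(z)$ is $1+zVG(z)$. On $\operatorname{Ran}1_{\mathcal A}$,
$$
(1+iVG(i))(1-zVG_0(z))=1-(1+iVG(i))V\,1_{\mathcal A}\big(zG_0(z)-iG_0(i)\big)1_{\mathcal A}. \tag{4.1}
$$
The operator $zG_0(z)-iG_0(i)$ is a function of $H_0$ that vanishes at zero and at infinity. Its fibres are therefore compact, and so are its blocks. By Lemma 3.2 the blocks remain compact at $z=\underline\omega$. Hypothesis 1.4 and the Fredholm alternative give invertibility.

The operators $V$ and $G(i)$ depend strongly continuously on the marks $\alpha$. So (4.1) is norm continuous in the marks, and the bound is uniform for fixed sites.

Now use induction on $n_0$. A set of large diameter splits into two distant groups, whose interaction is small by Lemma 3.2. Up to translation, only finitely many sets of sites remain. ∎

*Proof of Proposition 1.5.* For i, use Lemma 3.1 and fix $\mathcal A$. Away from the discrete set, (4.1) is the identity plus a compact operator. It is holomorphic and invertible for $\operatorname{Im}z>0$, and norm continuous up to the real axis. Such a family is invertible at almost every real point [20, §1.8]. There are countably many $\mathcal A$.

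For ii, the Fermi surfaces are regular spheres, so Hypothesis 1.3 holds. If $j=\underline\omega VRj$, then $Rj$ is an outgoing field. It radiates no energy, because $\operatorname{Im}\langle j,Rj\rangle=0$. By Rellich's lemma [6] and analyticity it vanishes outside the particles. Its restriction to one particle is then a compactly supported solution of a constant coefficient Maxwell system at nonzero frequency. Fourier transformation shows that it vanishes. ∎

The resolvent identity gives the optical theorem,
$$
\operatorname{Im}\mathsf T_p=\pi\,\mathsf T_p^*\rho(\underline\omega)\mathsf T_p=\pi\,\mathsf T_p\rho(\underline\omega)\mathsf T_p^* .
$$
Let $\overline{\mathsf T}=\int\mathsf T_p\,dp$. It is periodic and of finite range, and $\Sigma=\Pi\overline{\mathsf T}\Pi$. The optical theorem implies
$$
\operatorname{Im}\overline{\mathsf T}\ge0,\qquad\mathcal L\Pi=0,\qquad\int\operatorname{tr}\mathcal Lb\,d\nu=0. \tag{4.2}
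$$
Expansion in powers of $\mathcal L_+$ shows that $e^{T\mathcal L}$ is completely positive. It fixes $\Pi$, so it is a contraction in the supremum norm. By the Trotter formula, so is $e^{T(ik\cdot v+\mathcal L)}$. Contractivity persists if $\mathcal L_+$ is multiplied by a function with values in $[0,1]$.

## 5. Stability

In this section we keep only the points with $|n|\le h^{-5}$.

**Theorem 5.1.** *Fix $n_0\ge30$. Outside an event of probability $O(h^{n_0})$, for all $\lambda\in I$, all $n$, all $y\in L^2$ and $q=2,4,\infty$,*
$$
\big\|(\|G_{mn}\|)_m\big\|_{\ell^q}\prec N_q,\qquad\int_I\|G(z)y\|_q^2\,d\lambda\prec N_q^2\|y\|^2. \tag{5.1}
$$
*The same holds for $G^*$, and after any one or two points with $|n|\le h^{-5}$ are added.*

*Proof.* Put $\ell=h^{-\beta}$, $\eta_*=h^{2-\beta}$, $z_*=\lambda+i\eta_*$ and $s=\log^2h$. A subscript $*$ means evaluation at $z_*$. Let $\mathcal O$ be the set of occupied sites and $\mathcal R$ the set of retained ones.

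Let $F$ and $W^{\rm near}$ consist of the blocks of $G_0$ and $W$ with $|m-n|\le\ell$, and put $K=W-W^{\rm near}$. Then $G_0=F+K+O(h^\infty)$ in norm, and
$$
\|K_*\|\le C/\eta_*,\qquad\|K_*\chi_n\|_2^2+\|\chi_nK_*\|_2^2\le C/\eta_*,\qquad\|(K_*)_{mn}\|\le C\ell^{-\sigma}. \tag{5.2}
$$

**I. Random restrictions.** Let $Z$ be a finite sum of independent positive trace class operators of norm at most $L$. The matrix Chernoff bound [19, Chapters 5 and 7], extended by finite rank approximation, states that
$$
\mathbb E\operatorname{tr}(e^{Z/L}-1)\le\operatorname{tr}\big(e^{(e-1)\mathbb EZ/L}-1\big).
$$
So $\|Z\|\le2\|\mathbb EZ\|+sL$ except with probability at most $4e^{-s}L^{-1}\operatorname{tr}\mathbb EZ$.

Sites are occupied independently, with probability at most $h^2$. Let $X$ be independent of $\mathcal O$, with $\|\chi_nX\|_2\le h^{-C}$. Taking $Z=\sum_{n\in\mathcal O}X^*1_{\{n\}}X$ gives, with probability $1-O(h^\infty)$,
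$$
\|1_{\mathcal O}X\|^2\le C\Big(h^2\|X\|^2+s\max_{|n|\le2h^{-5}}\|\chi_nX\|^2+h\Big). \tag{5.3}
$$
In particular $\|1_{\mathcal O}\mathsf w\|\prec1$. By (5.2) also
$$
\|K_*1_{\mathcal O}\|^2\le Cs/\eta_*,\qquad\|\chi_nK_*1_{\mathcal O}\|^2+\|1_{\mathcal O}K_*\chi_n\|^2\le C(h^\beta+s\ell^{-2\sigma}). \tag{5.4}
$$
For a fixed set $\mathcal A$ of sites, $\mathcal O\cap\mathcal A$ and $\mathcal O\setminus\mathcal A$ are independent. So (5.3) and (5.4) yield
$$
\|1_{\mathcal O\cap\mathcal A}K_*1_{\mathcal O\setminus\mathcal A}\|^2\le Cs^2(h^\beta+\ell^{-2\sigma}).
$$
Choose $\mathcal A$ by fair coin tosses. The part of $1_{\mathcal R}K_*1_{\mathcal R}$ that links different defects is four times the average over $\mathcal A$ of $1_{\mathcal R\cap\mathcal A}K_*1_{\mathcal R\setminus\mathcal A}$. The other part is $O(\ell^{-\sigma})$. All norms are polynomially bounded, so Markov's inequality gives
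$$
\|1_{\mathcal R}K_*1_{\mathcal R}\|=o(1) \tag{5.5}
$$
with probability $1-O(h^\infty)$. A net of polynomial size makes these bounds simultaneous in $\lambda$. By (5.4) and Lemma 3.3 they survive the addition of two points.

**II. Clusters.** Link two retained points if their distance is at most $\ell+2r$. The probability that some ball of radius $3(n_0+3)\ell$ contains more than $n_0$ points is at most $Ch^{-15}(h^2\ell^3)^{n_0+1}=O(h^{n_0})$. Off this event each connected cluster has at most $n_0+2$ points, even after the additions.

On $\operatorname{Ran}1_{\mathcal R}$, the operator $1-zVF$ is a direct sum over clusters. By Lemma 3.2 each summand is within $o(1)$ of an operator of Lemma 4.1. Thus
$$
Y_0=(1-zVF)^{-1}zV
$$
is uniformly bounded, has range at most $C\ell$, and equals $1_{\mathcal R}Y_01_{\mathcal R}$. The same holds at $z_*$.

**III. The full transition operator.** Let $Y=zV+z^2VGV$. Then
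$$
G=G_0+G_0YG_0,\qquad Y=Y_0+Y_0(G_0-F)Y=Y_0+Y(G_0-F)Y_0. \tag{5.6}
$$
By (5.5), $Y_*$ and $1_{\mathcal R}G_0(z_*)1_{\mathcal R}$ are bounded, and hence so is $1_{\mathcal R}G_*1_{\mathcal R}$. By (2.1),
$$
\|G_*1_{\mathcal R}\|^2+\|1_{\mathcal R}G_*\|^2\le C/\eta_* .
$$
The identity $G=G_*+(z-z_*)G_*PG_*+(z-z_*)^2G_*PGPG_*$ now gives
$$
\|Y\|\le C\eta_*/\eta\prec1 .
$$

**IV. Conclusion.** Put $\Gamma=K+KYK$. From (5.6),
$$
G=F+FY_0F+(1+FY_0)\,\Gamma\,(1+Y_0F)+O(h^\infty).
$$
Use $K=\mathsf wU\mathsf w-W^{\rm near}$, Lemma 3.3, and the bounds $\|1_{\mathcal R}\mathsf w\|,\|W^{\rm near}\|,\|Y\|\prec1$. They give
$$
\|\Gamma y\|_q\prec N_q\big(\|\mathsf wy\|_2+\|W^{\rm near}y\|_2\big).
$$
For $y=\chi_n$ the bracket is $O_\prec(1)$. The operators $F$ and $Y_0$ have bounded blocks and range $C\ell$, so they cost only powers of $\ell$. Blocks of $G$ with $|m-n|>h^{-3}$ are negligible by (2.2), so the $O(h^\infty)$ term is harmless. This proves the first estimate.

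For a vector $y$ the same bounds give $\|Gy\|_q\prec N_q(\|\mathsf wy\|+\|y\|)$. Integration in $\lambda$ proves the second. The argument for $G^*$ is symmetric. ∎

Return to the infinite medium, and let $\Omega_n$ be the good event of Theorem 5.1 translated to the site $n$. By (2.2) and the resolvent identity, on $\Omega_n$ the first bound in (5.1) holds for all rows and columns with index within $2h^{-4}$ of $n$. This remains true with two added points.

## 6. Decoupling

Write $\Delta_p\Phi=\Phi(\xi+\delta_p)-\Phi(\xi)$. We use the Mecke formula and the covariance identity [12, Theorems 4.1 and 20.2],
$$
\mathbb E\sum_{p\in\xi}\Phi(p,\xi)=h^2\int\mathbb E\,\Phi(p,\xi+\delta_p)\,dp, \tag{6.1}
$$
$$
\mathbb E\,\Phi\Psi-\mathbb E\Phi\,\mathbb E\Psi=h^2\int_0^1\!\!\int\mathbb E\big[\Delta_p\Phi(\xi^s)\,\Delta_p\Psi(\xi)\big]\,dp\,ds. \tag{6.2}
$$
Here $\xi^s$ is obtained by keeping each point of $\xi$ with probability $s$ and adding an independent process of intensity $(1-s)h^2dp$. It has the law of $\xi$. Identity (6.2) holds for square integrable functions with square integrable differences, which (2.2) guarantees below. By finite rank approximation it extends to the operator products and traces that we use.

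Fix $z,z'\in I+i\eta$ and a length $5r\le L\le h^{-1}$. In this section $\prec$ allows an additional factor $L^C$. Let $\chi_n^L$ be the sum of the $\chi_m$ with $|m-n|\le L$. Define
$$
g_{mn}=\mathbf 1_{|m-n|\le2L}+\sum\|\chi_m^LG\chi_n^L\|,
$$
where the sum is over $G(z)$, $G(z')$ and their adjoints. When a point $p$ is used as an index, it stands for its site.

The resolvent identity gives
$$
\Delta_pG=GZ_pG,\qquad Z_p=z\,\Delta_pV+z^2(\Delta_pV)\,G(\xi+\delta_p)\,(\Delta_pV). \tag{6.3}
$$
The operator $Z_p$ is supported within distance $3r$ of $p$. Let $\mathcal E_p$ be the event that $\xi$ has no point within $2r$ of $p$, and put $\tau_p=\mathbf 1_{\mathcal E_p}Z_p$. This is the transition operator of a defect inserted in the random medium. For $\psi=Gy$ with $y$ deterministic, one has on $\mathcal E_p$
$$
zV_p\,\psi(\xi+\delta_p)=\tau_p\psi,\qquad\psi(\xi+\delta_p)=\psi+G\tau_p\psi,\qquad\tau_p=zV_p+zV_pG\tau_p. \tag{6.4}
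$$

Call a family of random operators $\Theta_n=\chi_n^L\Theta_n\chi_n^L$ **local** if
$$
\|\Theta_n\|\prec1,\qquad\|\Delta_p\Theta_n\|\prec g_{np}^2\qquad\text{on }\Omega_n,\text{ for }|p-n|\le h^{-4},
$$
and if these bounds hold without restriction with an extra factor $h^{-C}$. Products and adjoints of local families are local. By (6.3) and Theorem 5.1, $\chi_n^LG\chi_n^L$ is local. So is $\tau=\tau_{(n,\alpha)}$, uniformly in $\alpha$. For $|p-n|\le2r$ use the bound with two added points. For other $p$ use
$$
\Delta_p\tau=\tau(\xi+\delta_p)\,(\Delta_pG)\,\tau .
$$

**Lemma 6.1.** *Let $\Theta,\Theta'$ be local, and let $y,y'$ be deterministic unit vectors. Let $\psi=G(z)y$, and let $\psi'$ be either $G(z')y'$ or $y'$. Then*
$$
\|\mathbb E\,\Theta_n\Theta_n'-\mathbb E\Theta_n\,\mathbb E\Theta_n'\|\prec h^\sigma,
$$
$$
\sum_n\big|\mathbb E\langle\psi',(\Theta_n-\mathbb E\Theta_n)\psi\rangle\big|\prec h^\sigma\|\psi\|_{\mathbb P}\|\psi'\|_{\mathbb P}+h^{10}.
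$$

*Proof.* Apply (6.2). By (2.2), $g_{np}\le h^{-C}e^{-c\eta|n-p|}$ always. Also $\psi_n:=\|\chi_n^L\psi\|$ and $\psi'_n:=\|\chi_n^L\psi'\|$ are dominated by deterministic sequences of $\ell^2$ norm at most $h^{-C}$. So the terms with $|n-p|>h^{-4}$ are negligible. The terms where $\xi$ or $\xi^s$ lies outside $\Omega_n$ total $O(h^{n_0-C})$. We fix $n_0$ so large that this is $O(h^{10})$.

Let $\tilde g$ denote $g$ evaluated at $\xi^s$. The remaining part of the first covariance is $O_\prec$ of
$$
h^2\sum_p\tilde g_{np}^2g_{np}^2\prec h^2N_4^4=h^{4\sigma}.
$$
For the second, (6.3) gives $\|\chi_n^L\Delta_p\psi\|\prec g_{np}\psi_p$, and $g_{np}\prec1$. So the sum is controlled by the expectation of
$$
h^2\sum_{n,p}\tilde g_{np}^2\,g_{np}\,(\psi_p\psi_n'+\psi_n\psi_p'+\psi_p\psi_p').
$$
On the remaining terms, the kernel $\tilde g^2g$ has row and column sums $O_\prec(N_4^2N_2)=O_\prec(h^{-2+2\sigma})$. Schur's test finishes the proof. ∎

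Let $j=zV\psi$, so that $(H_0-z)\psi=y+j$.

**Lemma 6.2.** *One has $\|\mathbb EG_{mn}-R_{mn}\|\prec h^\sigma\langle m-n\rangle$ and $\|\mathbb E\tau_p-\mathsf T_p\|\prec h^\sigma$. For $\|y\|=1$,*
$$
\|j\|_{\mathbb P}\prec h\|\psi\|_{\mathbb P}+h^5,\qquad\|\mathbb Ej-h^2\overline{\mathsf T}\,\mathbb E\psi\|\prec h^{2+\sigma}\|\psi\|_{\mathbb P}+h^{10}. \tag{6.5}
$$

*Proof.* Take $L=5r$. By (6.1) and (6.4),
$$
\mathbb E\|j\|^2=h^2\int\mathbb E\|\tau_p\psi\|^2dp,\qquad \mathbb Ej=h^2\int\mathbb E\,\tau_p\psi\,dp .
$$
The first identity gives the first bound in (6.5), with the bad events treated as above.

Put $\Xi=h^2\int\mathbb E\tau_p\,dp$. Since $\operatorname{Im}G\ge0$, formula (6.3) shows that the negative part of $\operatorname{Im}\mathbb E\tau_p$ is $O_\prec(\eta)$. So $\Xi$ satisfies the assumptions of Lemma 3.4. By Lemma 6.1,
$$
\|(H_0-z-\Xi)\mathbb E\psi-y\|=\|\mathbb Ej-\Xi\,\mathbb E\psi\|\prec h^{2+\sigma}\|\psi\|_{\mathbb P}+h^{10}. \tag{6.6}
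$$
Take $y=\chi_ny$, so that $\|\psi\|_{\mathbb P}\prec h^{-1}$, and apply $\chi_mM$. This gives $\|\mathbb EG_{mn}-M_{mn}\|\prec h^\sigma$. Lemma 3.4 then proves the claim about $\mathbb EG$.

Next average the last identity in (6.4), using Lemma 6.1 and $\mathbb P(\mathcal E_p)=1-O(h^2)$. The result is
$$
(1-\underline\omega V_pR)\,\mathbb E\tau_p=\underline\omega V_p+O_\prec(h^\sigma).
$$
Lemma 4.1 gives the claim about $\mathbb E\tau_p$. Inserting it in (6.6) completes (6.5). ∎

**Proposition 6.3.** *There is $C_0$ with the following property. Let $B$ be deterministic, with $[B]:=\sup_{m,n}\langle m-n\rangle^{C_0}\|B_{mn}\|$ finite. Let $\psi=G(z)f$ and $\psi'=G(z')f$, and put $j'=z'V\psi'$. Then*
$$
\Big|\mathbb E\langle j',B\psi\rangle-h^2\!\int\mathbb E\big\langle\psi',\mathsf T_p^*B(1+R\mathsf T_p)\psi\big\rangle dp\Big|\prec[B]\big(h^{2+\sigma}\|\psi\|_{\mathbb P}\|\psi'\|_{\mathbb P}+h^{10}\big),
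$$
*with no dependence on $L$.*

*Proof.* Let $\tau_p'$ denote $\tau_p$ at $z'$. By (6.1) and (6.4),
$$
\mathbb E\langle j',B\psi\rangle=h^2\int\mathbb E\langle\psi',\tau_p'^*B(1+G\tau_p)\psi\rangle\,dp .
$$
Suppose first that $\|B\|\le1$ and that $B$ has range at most $L-r$. Then $\tau_p'^*B(1+G\tau_p)$ is local. Lemma 6.1 replaces it by its mean and factors that mean. Lemma 6.2 identifies the factors.

A general $B$ is the sum of its diagonals $m-n=l$. For $|l|\le h^{-1}/2$ take $L=|l|+5r$. The loss $L^C$ is summable if $C_0$ is large. The other diagonals have total norm $O(h^3[B])$. ∎

## 7. Waves in the random crystal and $t\le h^{-2-\beta}$

### 7.1. Frequency filtering

Choose a real $\phi_0\in C_0^\infty(-1,1)$ with $\phi_0(0)=1$, and put $\phi(\lambda)=\phi_0(h^{-1/2}(\lambda-\underline\omega))$. With $\psi=G(z)f$ and $j=zV\psi$ define
$$
\tilde u(t)=\frac1{2\pi i}\int\phi\,e^{-izt}\psi\,d\lambda,\qquad\tilde\jmath(t)=\frac1{2\pi i}\int\phi\,e^{-izt}j\,d\lambda,\qquad t_0=h^{-3/4}.
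$$

**Lemma 7.1.** *For $0\le t\le t_0$, $\|u(t)-e^{-i\underline\omega t}f\|_{\mathbb P}\le Ch^{1/4}$. For $t_0\le t\le1/\eta$, one has $\|\tilde u\|\le C$ and*
$$
i\partial_t\tilde u=H_0\tilde u-\tilde\jmath+O(h^\infty), \tag{7.1}
$$
$$
\|\tilde u-u\|_{\mathbb P}+\|V\tilde u\|_{\mathbb P}+\|(H_0-\underline\omega)\tilde u\|_{\mathbb P}\prec h^{1/4}. \tag{7.2}
$$

*Proof.* Since $f$ is deterministic, $\|Vf\|_{\mathbb P}\le Ch$. So $\|(H-\underline\omega)f\|_{\mathbb P}\le Ch$, which gives the first claim.

Let $\check\phi(s)=(2\pi)^{-1}\int\phi\, e^{-i\lambda s}d\lambda$. Then
$$
\tilde u(t)=\int_{-\infty}^t\check\phi(s)\,e^{\eta s}e^{-i(t-s)H}P^{-1}f\,ds .
$$
The function $e^{i\underline\omega s}\check\phi(s)$ has integral one and decays rapidly on the scale $h^{-1/2}\ll t_0$. Hence $\|\tilde u\|\le C$, $\|\tilde u-u\|_{\mathbb P}\le Ch^{1/2}$ and $\|(i\partial_t-\underline\omega)\tilde u\|\le Ch^{1/2}$.

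Equation (7.1) follows from $(H_0-z)\psi=f+j$. Finally, (6.5) and (2.1) give
$$
\|\tilde\jmath\|_{\mathbb P}+\|V\tilde u\|_{\mathbb P}\prec|I|^{1/2}h\,\eta^{-1/2}\prec h^{1/4}.
$$
Together with (7.1) this proves (7.2). ∎

### 7.2. The energy balance

Put $T_0=h^2t_0$ and $\mathcal F_b(T)=\mathbb E\langle\tilde u,e_kb\,\tilde u\rangle$ at $t=T/h^2$. Let $|b|$ be the $C^{C_0}$ norm of the symbol $b$, where $C_0\ge5$ is an integer. Define
$$
(\rho_b)_{mn}=\int_Se^{i\theta\cdot(m-n)}b\,\Pi\,d\nu,\qquad Q_b=2\pi\int\mathsf T_p^*\rho_b\mathsf T_p\,dp .
$$
The symbol of $Q_b$ is a trigonometric polynomial of fixed degree. It satisfies
$$
\|Q_b\|\le C\int_S\|b\|\,d\nu,\qquad\Pi Q_b\Pi=\mathcal L_+(b\Pi)\ \text{ on }S. \tag{7.3}
$$

**Proposition 7.2.** *If the smooth symbol $b$ commutes with $H_0$, then for $T_0\le T\le h^{-\beta}$,*
$$
\mathcal F_b(T)-\mathcal F_b(T_0)=\int_{T_0}^T\mathcal F_{\mathcal Kb}(T')\,dT'+O_\prec(h^\sigma|b|),
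$$
*where $\mathcal Kb=i(k\cdot\Lambda)b+i(b\overline{\mathsf T}-\overline{\mathsf T}^*b)+Q_b$.*

*Proof.* Let $B=e_kb$. Then $i[H_0,B]=ih^2e_k(k\cdot\Lambda)b$. By (7.1), up to $O(h^\infty|b|)$,
$$\partial_t\langle\tilde u,B\tilde u\rangle=\langle\tilde u,i[H_0,B]\tilde u\rangle-i\langle\tilde\jmath,B\tilde u\rangle+i\langle\tilde u,B\tilde\jmath\rangle .
$$
Integrate in time and take expectations. Write the last two terms as integrals over $\lambda,\lambda'\in I$, and apply Proposition 6.3 to $B$ and $B^*$. The time integral produces a kernel bounded by $C/(|\lambda-\lambda'|+\eta)$. By Schur's test and (2.1), the total error is
$$
O_\prec(h^{2+\sigma}\eta^{-1}|b|)=O_\prec(h^\sigma|b|).
$$
The main term does not depend on $\lambda,\lambda'$. It is the time integral of $h^2\,\mathbb E\langle\tilde u,B'\tilde u\rangle$, with
$$
B'=i(B\overline{\mathsf T}-\overline{\mathsf T}^*B)-i\int\mathsf T_p^*(BR-R^*B)\mathsf T_p\,dp .
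$$
On cell $m$ one has $e_k=e^{ih^2k\cdot n}+O(h^2\langle m-n\rangle)$. So moving $e_k$ to the left in $B'$ costs $O(h^2|b|)$. Since $b$ commutes with $H_0$, one has $bR-R^*b=2\pi i\rho_b$. ∎

### 7.3. Band crossings

Let $\delta=h^{\sigma_1}$, where $\sigma_1>0$ is small and independent of $\beta$. Choose a smooth scalar function $0\le\zeta\le1$ on $\mathbb T^3$, with $|\partial^l\zeta|\le C_l\delta^{-|l|}$. It equals one within distance $c\delta$ of $\{d\ge\delta\}\subset S$ and vanishes beyond distance $2c\delta$. For small $c$, the band and (3.1) extend to distance $4c\delta$. By (1.2), $\nu\{\zeta\ne1\}\le C\delta^\sigma$.

We take $\sigma_1$ so small that each of the finitely many terms $h^\sigma\delta^{-C}$ below is at most $\delta^\sigma$.

**Lemma 7.3.** *For $t_0\le t\le1/\eta$, $\|(1-\zeta)\tilde u(t)\|_{\mathbb P}^2\prec\delta^\sigma$.*

*Proof.* Apply Proposition 7.2 with $k=0$ and $b=1-\zeta$. This symbol is scalar and nonnegative. So (4.2) and (7.3) give
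$$
\mathcal Kb=-2b\operatorname{Im}\overline{\mathsf T}+Q_b\le C\delta^\sigma .
$$
Also $\mathcal F_b(T_0)\prec h^{1/4}$, by Lemma 7.1 and Definition 1.7. Conclude with $b^2\le b$. ∎

If $b$ is any smooth symbol supported in $\operatorname{supp}\zeta$, then
$$
\mathcal F_b-\mathcal F_{\Pi b\Pi}=O_\prec(h^{1/4}\delta^{-C}|b|). \tag{7.4}
$$
To see this, let $\zeta_1$ be a similar cutoff equal to one on $\operatorname{supp}\zeta$, and put $\Pi'=\zeta_1(1-\Pi)$. Then $b-\Pi b\Pi=b\Pi'+\Pi'b\Pi$. Moreover $\|[e_k,\Pi']\|\le h^2\delta^{-C}$ and $\|\Pi'\tilde u\|\le C\delta^{-1}\|(H_0-\underline\omega)\tilde u\|$. Now use (7.2).

### 7.4. Fluctuations

**Lemma 7.4.** *Let $B$ and $y$ be deterministic, with norms at most one. For $0\le t\le1/\eta$, the variances of $\langle u(t),Bu(t)\rangle$ and $\langle y,u(t)\rangle$ are $O_\prec(h^\sigma)$.*

*Proof.* Lemma 7.1 covers $t\le t_0$. The part of $f$ outside $|x|\le h^{-4}$ has norm at most $h$. By finite speed we may therefore work in the truncated medium of §5. The bound $\|\tilde u-u\|_{\mathbb P}\le Ch^{1/2}$ holds there too, so we may replace $u$ by $\tilde u$.

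With $L=5r$ put $a_n(y)=\int_I\|\chi_n^LGy\|^2d\lambda$, and define $a_n^*$ in the same way with $G^*$. On the good event of Theorem 5.1, simultaneously for all $y$, both sequences have $\ell^2$ norm $O_\prec(N_4^2\|y\|^2)$ and supremum $O_\prec(\|y\|^2)$. By (6.3) and the Cauchy–Schwarz inequality,
$$
|\langle y,\Delta_p\tilde u\rangle|^2\prec a_p^*(y)\,a_p(f),\qquad\text{and hence}\qquad\|\Delta_p\tilde u\|^2\prec a_p(f).
$$
These bounds apply in particular to $y=B\tilde u$ and $y=B^*\tilde u$. For both observables $\Phi$ it follows that
$$
h^2\int|\Delta_p\Phi|^2dp\prec h^2N_4^4=h^{4\sigma}.
$$
By (6.2), the variance is at most the expectation of the left side. The bad event contributes $O(h^{n_0-C})$. ∎

### 7.5. Proofs of Theorems 1.8 and 1.9

*Proof of Theorem 1.8.*

**I. Test functions.** On $\operatorname{supp}\zeta$ put $\Sigma=\Pi\overline{\mathsf T}\Pi$. For symbols $b=\Pi b\Pi$ supported there, define
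$$
\mathcal G_0b=i(k\cdot v)b+i(b\Sigma-\Sigma^*b),\qquad\mathcal Gb=\mathcal G_0b+\zeta\,\Pi Q_b\Pi .
$$
Let $b_T^\zeta=e^{T\mathcal G}(\zeta\Pi a\Pi)$. Its restriction to $S$ solves (1.4) with $\mathcal L_+$ replaced by $\zeta\mathcal L_+$. It is therefore uniformly bounded on $S$, by §4.

The semigroup $e^{T\mathcal G_0}$ is a pointwise contraction. Duhamel's formula, (7.3) and (3.1) give
$$
|b_T^\zeta|+|\mathcal Gb_T^\zeta|\prec\delta^{-C},\qquad\sup_{\mathbb T^3}\|b_T^\zeta\|\prec1,\qquad T\le h^{-\beta}. \tag{7.5}
$$

**II. Duality.** Define $r_b$, which is linear in $b$, by
$$
\mathcal F_b(T)=\mathcal F_b(T_0)+\int_{T_0}^T\mathcal F_{\mathcal Gb}\,dT'+r_b(T).
$$
In Proposition 7.2, discard $(1-\zeta)Q_b$ by Lemma 7.3. Compress the rest with $\Pi$, using (7.4) and (3.1). This gives
$$
r_b\prec h^\sigma\delta^{-C}|b|+\delta^{\sigma/2}\sup_S\|b\| .
$$
The derivative in $T'$ of $(\mathcal F-r)_{b^\zeta_{T-T'}}(T')$ is $r_{\mathcal Gb^\zeta_{T-T'}}(T')$. Integrate it and use (7.5). By Lemma 7.3 and (7.4) we may also replace $a$ by $b_0^\zeta$. With Lemma 7.1 this yields
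$$
\mathcal F_a(T)=\langle f,e_kb_T^\zeta f\rangle+O_\prec(\delta^{\sigma/2}). \tag{7.6}
$$

**III. Removal of the cutoff.** On $S$, the difference $b_T-b_T^\zeta$ solves (1.4) with a source. Both the source and the initial value are bounded and supported in $\{\zeta\ne1\}$.

The semigroup $e^{T\mathcal G_0}$, now taken on all of $S$, preserves this support. On functions with this support, $\mathcal L_+$ has norm $O(\delta^\sigma)$. Duhamel's formula and contractivity give
$$
\|b_T-b_T^\zeta\|\le C(1+T)^2\delta^\sigma\qquad\text{on }S\cap\{\zeta=1\}.
$$
Up to $O(h^{1/2})$, $\hat f$ is supported within distance $h^{1/2}$ of $S_0$. By (7.5) we may therefore replace $b_T^\zeta$ in (7.6) by the extension of $b_T$ from Definition 1.7.

**IV. Conclusion.** Lemma 7.1 replaces $\tilde u$ by $u$ and reduces the times $T\le T_0$ to $T=T_0$. Lemma 7.4 removes the expectation. The total error is $Ch^{c-C'\beta}$, with $c>0$ and $C'$ independent of $\beta$. Choose $\beta$ small, and let $\gamma=\min(\beta,c/2)$. ∎

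*Proof of Theorem 1.9.* By (6.5), (2.1) and Plancherel's theorem,
$$
\int_0^{1/\eta}\|\mathbb E\tilde\jmath-h^2\overline{\mathsf T}\,\mathbb E\tilde u\|\,dt\prec h^\sigma .
$$
The semigroup $e^{-it(H_0-h^2\overline{\mathsf T})}$ is a contraction, by (4.2). So Lemma 7.1 gives
$$
\mathbb Eu(t)=e^{-it(H_0-h^2\overline{\mathsf T})}f+O_\prec(h^\sigma).
$$
Up to an error $O(h)$, the Bloch transform of the packet is $h^{-3/2}\sum_l\hat w_l(0,(\theta-\underline\theta)/h)\,\Pi(\theta)\varphi_l$, cut off near $\underline\theta$. Let $y(t)$ be its image under $e^{-it(\omega-h^2\Sigma)}$. Then
$$
y+h^2(H_0(\theta)-\omega)^{-1}(1-\Pi)\overline{\mathsf T}y
$$
solves the averaged equation with residual $O(h^4)$.

Expand $\omega$ to second order at $\underline\theta$, and freeze $\Sigma$ and $\Pi$ there. This changes $y$ by $O(h+h^3t)$ and produces $u_{\rm coh}$. Lemma 7.4 completes the proof. ∎

## 8. The diffusive time scale

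*Proof of Theorem 1.10.* The map $b\mapsto i(b\Sigma-\Sigma^*b)$ is invertible in the supremum norm, because its semigroup decays exponentially. The operator $\mathcal L_+$ is compact. Indeed, it factors through finitely many blocks of $\rho_b$, and approximating $\Pi$ and the exponentials in $L^1(\nu)$ by simple functions gives maps of finite rank. So $\mathcal L$ is Fredholm of index zero. By (4.2) and the assumption on its kernel, its range is $\{b:\int\operatorname{tr}b\,d\nu=0\}$.

Time reversal $(\mathbf E,\mathbf H)\mapsto(\overline{\mathbf E},-\overline{\mathbf H})$ sends $\theta$ to $-\theta$ and preserves frequency and multiplicity. Hence $\int v\operatorname{tr}\Pi\,d\nu=0$. So $c_k$ exists, it may be taken Hermitian, and $D(k)$ is well defined.

Expanding the square and using (4.2) gives, for Hermitian $b$,
$$
-\int\operatorname{tr}(b\,\mathcal Lb)\,d\nu=\pi\iiint\big\|b(\theta')\mathsf T_\alpha(\theta',\theta)-\mathsf T_\alpha(\theta',\theta)b(\theta)\big\|_{\rm HS}^2\,d\nu\,d\nu\,d\alpha. \tag{8.1}
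$$
With $b=c_k$ this shows that $D(k)\ge0$. If $D(k)=0$, then $\mathcal L_+c_k=2(\operatorname{Im}\Sigma)c_k$ almost everywhere. Then $\operatorname{tr}\mathcal Lc_k=0$, which means $k\cdot v=0$.

Solve $\mathcal Lc'=(k\cdot v)c_k-D(k)\Pi$. As a function of $T'\in[0,T]$,
$$
e^{-D(k)T'/T}\big(\Pi+iT^{-1/2}c_k+T^{-1}c'\big)
$$
satisfies (1.4), with $k/\sqrt T$ in place of $k$, up to a residual $O(T^{-3/2})$. By contractivity, the solution with initial value $\Pi$ satisfies
$$
b_T=e^{-D(k)}\Pi+O(T^{-1/2}).
$$
Apply Theorem 1.8 with $a=1$ and wave vector $k/\sqrt T$. Since $\Pi f-f\to0$ and $e_{k/\sqrt T}f-f\to0$,
$$
\int e^{ih^2k\cdot x/\sqrt T}\,|u(T/h^2,x)|^2dx\longrightarrow e^{-D(k)}\qquad\text{in }L^2(\mathbb P),
$$
locally uniformly in $k$. By (7.2), $|u|^2$ may be replaced by the energy density $\langle u,Pu\rangle$. Convergence of the Fourier transforms gives the asserted weak convergence in probability. ∎

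**Example 8.1.** The hypotheses of Theorem 1.10 hold for small balls in vacuum with $\mu=1$, $\epsilon=1+s$ and $s\neq0$ small. By symmetry $\Sigma$ is scalar. Identify $\mathbb K(\theta)$ with the electric amplitudes orthogonal to $\theta$. As $s\to0$, $s^{-2}\mathcal L$ converges in norm to a collision operator whose amplitude is a nonvanishing multiple of the projection from $\theta^\perp$ to $\theta'^\perp$.

Elements of the kernel of this limit are continuous. Apply (8.1) to them at $\theta'\perp\theta$. It shows that $\theta\wedge\theta'$ is an eigenvector of $b(\theta)$ and of $b(\theta')$, with the same eigenvalue. So $b$ is scalar and constant. The dimension of the kernel of a Fredholm operator cannot increase under small perturbations, which proves the claim.
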